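\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem, hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Jumps}{\mathfrak{J}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\epsilon}{\varepsilon}

\title[Activated random walk on expanders]{Density conjecture and locality for activated random walk on expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the density conjecture for activated random walk on regular expanders of bounded degree, at every sleep rate. Three quantities agree: the stationary density of the driven-dissipative chain, the density at which the fixed-energy stabilization time changes from linear to exponential, and the critical density of the local limit of the graphs. On random $d$-regular graphs, the common value is the critical density of the $d$-regular tree. A vanishing sink probability $q_n$ selects this density if and only if $q_n=e^{-o(n)}$. For a range of sink strengths, the chain also has cutoff at this density.
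\end{abstract}

\maketitle

\section{Introduction}

Bak, Tang, and Wiesenfeld proposed sandpiles as systems that become critical without being tuned \cite{BTW}. The standard explanation is that slow addition and weak loss of particles steer the density to the point where the conservative dynamics has an ordinary phase transition \cite{DMVZ}. This prediction is called the \emph{density conjecture}, and activated random walk (ARW) is the main model for which it is believed \cite{Rolla,LS}.

Particles in ARW are active or asleep. An active particle jumps to a uniform neighbor at rate $1$. When it is alone, it falls asleep at rate $\lambda\in(0,\infty)$, and it sleeps until another particle joins it. Write $p:=\lambda/(1+\lambda)$. In \emph{fixed-energy} ARW no particle is created or lost. In \emph{driven-dissipative} ARW a finite graph has a sink, and each step of a Markov chain adds one active particle and runs the dynamics until all remaining particles sleep.

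The density conjecture has been proved on the interval \cite{HJJ,Forien} and on the complete graph, where the critical density is $p$ \cite{JMT,JKM}. Those proofs depend on the linear order of the interval or on the exchangeability of the complete graph. Forien asks what survives on other graphs \cite{Forien}. We settle the conjecture for all regular expanders of bounded degree. No symmetry or girth assumption is made, and no formula for the critical density is available.

\subsection{Results}
Fix $\lambda$, an integer $d\ge3$, and $\gamma\in(0,1)$. An \emph{expander} is a simple $d$-regular graph $G=(V,E)$ whose random walk matrix $P$ has second largest eigenvalue at most $1-\gamma$. Throughout, $(G_n)$ is a sequence of expanders indexed by their number of vertices. Appendix~\ref{sec:notation} lists our conventions.

We allow two kinds of sink. Each jumping particle is lost with probability $q=q_n$, as in \cite{JKM}, and particles are lost on a set $\partial=\partial_n\subset V$, as in \cite{JMT}. Let $S_n$ be the number of particles in the stationary state. Define
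$$\mu(G_n):=\E S_n/n\quad\text{for the choice } q_n=1/n,\ \partial_n=\varnothing .$$
Our first theorem says that this particular choice does not matter.

\begin{theorem}\label{thm:stat}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $q_n=0$ and $1\le|\partial_n|=o(n)$, then $S_n/n-\mu(G_n)\overset{\P}\to0$.
\item If $\partial_n=\varnothing$ and $0<q_n\to0$, then $S_n/n-\mu(G_n)\overset{\P}\to0$ if and only if $q_n=e^{-o(n)}$.
\end{enumerate}
\end{theorem}

The same number is the threshold of the fixed-energy model. Let $\Jumps=\Jumps(\sigma)$ be the total number of jumps made when stabilizing a configuration $\sigma\in\N^V$ of active particles.

\begin{theorem}\label{thm:fixed}
Let $q_n=0$ and $\partial_n=\varnothing$. Fix $\epsilon\in(0,1)$ and $A<\infty$.
\begin{enumerate}[label=(\alph*)]
\item If $\sum_x\sigma_x\ge(\mu(G_n)+\epsilon)n$, then $\P(\Jumps\le e^{cn})\le e^{-cn}$ for large $n$, where $c=c(d,\gamma,\epsilon)>0$.
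\item If $\sum_x\sigma_x\le(\mu(G_n)-\epsilon)n$ and $\sum_x\sigma_x^2\le A^2n$, then $\Jumps\le C\epsilon^{-4}n$ w.h.p., where $C=C(d,\gamma,A)$.
\end{enumerate}
\end{theorem}

Next we identify $\mu(G_n)$ with the critical density of an infinite graph. Recall that $G_n$ \emph{converges locally} to a possibly random rooted graph $(\mathbb G,o)$ if the ball of each fixed radius around a uniform vertex converges in law to the ball around $o$. ARW on $\mathbb G$ \emph{fixates} if each vertex makes finitely many jumps.

\begin{theorem}\label{thm:local}
If $G_n$ converges locally to $(\mathbb G,o)$, then $\mu(G_n)$ converges to a constant $\mu_c$. Start ARW on $\mathbb G$ with i.i.d.\ numbers of active particles having mean $\mu$ and finite variance. Almost surely it fixates if $\mu<\mu_c$ and does not fixate if $\mu>\mu_c$.
\end{theorem}

Random regular graphs are expanders w.h.p.\ \cite{Friedman} and converge locally to the regular tree. This gives the following.

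\begin{corollary}
For uniformly random $d$-regular graphs, Theorems~\ref{thm:stat} and~\ref{thm:fixed} hold with $\mu(G_n)$ replaced by the critical density of ARW on the $d$-regular tree.
\end{corollary}

Our last theorem locates the mixing time.

\begin{theorem}\label{thm:cutoff}
Let $\partial_n=\varnothing$ and $n^{-C}\le q_n\le(\log n)^{-5}$ for some $C$. Fix $\epsilon>0$ and any sequence of vertices at which particles are added. After $(\mu(G_n)+\epsilon)n$ or more steps, the total variation distance to stationarity tends to $0$ from every initial state. After $(\mu(G_n)-\epsilon)n$ or fewer steps from the empty state, it tends to $1$.
\end{theorem}

\subsection{Discussion}
Theorems~\ref{thm:stat}--\ref{thm:local} together are the density conjecture. They compare the self-organized density with both the finite-volume and the infinite-volume phase transition. Stauffer and Taggi showed that the critical density of the regular tree lies in $(0,1)$ \cite{ST}. To our knowledge, it had not been related to the dynamics on any finite graph. Away from the interval, the known limit theorems concern mean-field structures, such as the complete graph and the village model of \cite{RRS}.

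Theorem~\ref{thm:local} also says that the critical density is a local quantity. Two sequences of expanders with the same local limit self-organize to the same density, and the critical density of a random limit is deterministic. The corresponding statements for percolation on expanders are due to Benjamini, Nachmias, and Peres \cite{BNP} and Sarkar \cite{Sarkar}.

Levine and Liang conjectured that ARW on lattices mixes as soon as enough particles have been added to reach the critical density \cite{LL}. This was proved for the interval in \cite{HJJM}, whose general mixing criterion we use for Theorem~\ref{thm:cutoff}. The earlier bounds for general graphs \cite{LL,BS} wait until internal DLA fills the graph, which takes at least $n$ particles.

\subsection{Proof Overviews}
We test a density by placing sinks on a fraction $\ell^{-4}$ of the vertices, for a large constant $\ell$, and asking whether the mean number of jumps per vertex exceeds $\ell/6$. Proposition~\ref{prop:fast} shows that if it does not, then the graph without sinks stabilizes in linear time. Proposition~\ref{prop:slow} shows that if it does, then stabilization takes exponential time. Each conclusion costs a small change of density.

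The obstacle is that the test depends on balls of radius $R=\ell^5$, and these have volume exponential in $R$. A union bound over such a ball needs failure probabilities far below $d^{-R}$. The number of jumps at one vertex is not this concentrated, since a few unlucky instructions nearby can change it.

We therefore average the jump counts over a random walk of $O(\log\ell)$ steps. Expansion lets us give each vertex in this average its own domain, which contains most of the walks from that vertex and overlaps little with the other domains. The average then fails to concentrate with probability at most $\exp(-\ell^K)$, for any $K$ that we choose (Lemma~\ref{lem:local}). To return from averages to single vertices, we condition on where the instructions are unbalanced. This conditioning is harmless because of a linear response bound that tolerates small changes in the law of the instructions (Lemma~\ref{lem:response}).

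For the fast phase we remove the sinks one scale at a time. For the slow phase we keep every particle active and move only those that are certain to move eventually. Certifying this requires looking ahead at the instructions, which biases them. We show that the information gained is small enough for a union bound and is forgotten after a bounded number of rounds.

\subsection{Comparison to \cite{JKM}}
Junge, Kaufman, and Meisel reduce ARW on the complete graph to a hitting problem for an urn. Theorem~\ref{thm:stat}(b) and Theorem~\ref{thm:fixed} are sparse counterparts of their results on sink strengths and on the stabilization time away from criticality. On a sparse graph the particle count does not reduce to an urn, and our proofs are unrelated to theirs. Their reduction also yields a Gumbel limit and hyperuniformity. We obtain nothing at that precision.

\subsection{Further questions}
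Is $S_n$ hyperuniform on random regular graphs with one sink vertex, and is its scaling limit Gumbel? Does the stationary configuration converge locally? What is the stabilization time at density exactly $\mu(G_n)$? Our proofs use the spectral gap throughout and say nothing about these questions or about $\mathbb Z^d$.

\subsection{Organization}
Section~\ref{sec:setup} develops the tools and states the main estimates. Sections~\ref{sec:main}--\ref{sec:cutoff} deduce the four theorems. Sections~\ref{sec:fast} and~\ref{sec:slow} prove Propositions~\ref{prop:fast} and~\ref{prop:slow}. Section~\ref{sec:lemmas} proves Lemmas~\ref{lem:response} and~\ref{lem:local}.

\section{Setup}\label{sec:setup}

For functions on $V$ write $\bar f:=\frac1n\sum_xf(x)$, $\langle f,g\rangle:=\overline{fg}$, and $\|f\|^2:=\langle f,f\rangle$. The \emph{density} of $X\subseteq V$ is $\bar X:=|X|/n$. Let $\Nb(y,j)$ be the ball of radius $j$ around $y$. The spectral gap gives
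\begin{equation}\label{eq:gap}
\langle f,Pf\rangle\le(1-\gamma)\|f\|^2+\gamma\bar f^{\,2}.
\end{equation}
By Cauchy--Schwarz, the right side is at most $(1-\gamma\delta)\|f\|^2$ if $f$ vanishes on a set of density $\delta$.

\subsection{Odometers}
Each vertex $x$ has a \emph{stack} of i.i.d.\ \emph{instructions} $(s_x(k),J_x(k))_{k\ge1}$. The jump $J_x(k)$ is a uniform neighbor of $x$, replaced by a loss with probability $q$. The independent $\mathrm{Bernoulli}(p)$ bit $s_x(k)$ records whether the usual site-wise stack has a sleep instruction between jumps $k-1$ and $k$. Stacks with $q=0$ are called \emph{standard}.

A vertex that receives $j\ge1$ particles in all, counting the initial ones, ends up making $F_x(j):=j-s_x(j)$ jumps. Put $F_x(0):=0$ and $F_x(\infty):=\infty$. Then $F_x$ is nondecreasing. Let $\mathsf N_{xy}(k)$ count the jumps to $y$ among the first $k$ instructions at $x$, and let $I_y(w):=\sum_{x\sim y}\mathsf N_{xy}(w_x)$.

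Given $\sigma\in\N^V$ and \emph{caps} $\zeta\in(\N\cup\{\infty\})^V$, call $w$ a \emph{supersolution} if
$$w_x\ge\zeta_x\wedge F_x\big(\sigma_x+I_x(w)\big)\qquad\text{for all }x.$$
Monotone iteration from zero produces the least supersolution $u(\sigma,\zeta)$, which satisfies these relations with equality. We call it the \emph{odometer}. It is nondecreasing in $\sigma$ and $\zeta$, and it depends only on the first $\zeta_x$ instructions at each $x$. A cap of zero acts as a sink. By the least action principle \cite{Rolla}, the odometer with caps $0$ on $\partial$ and $\infty$ elsewhere counts the jumps of ARW at each vertex.

To \emph{fire} an occupied vertex $x$ is to move one of its particles according to $J_x(1)$ and delete the first instruction at $x$. All particles stay active. The next lemma is a form of the least action principle and of the preemptive abelian property of \cite{HJJM}.

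\begin{lemma}\label{lem:fire}
Let $u$ and $u'$ be the odometers before and after firing $x$, with the same caps. Then $u\le\delta_x+u'$. Equality holds if $\zeta_x=\infty$ and $u_x\ge1$.
\end{lemma}

\begin{proof}
The new stack at $x$ satisfies $F_x(j+1)\le1+F_x'(j)$, with equality for $j\ge1$. The value of $\sigma+I(\delta_x+w)$ before firing exceeds that of $\sigma+I(w)$ after firing by exactly $\delta_x$. Hence $\delta_x+u'$ is a supersolution before firing. If $\zeta_x=\infty$ and $u_x\ge1$, then $u-\delta_x$ is a supersolution after firing.
\end{proof}

If we choose where to fire using only instructions already deleted, then the remaining stacks are again i.i.d. Let $S(\sigma)$ be the number of particles left by stabilizing $\sigma$ in the presence of a sink. Firing extra particles until they are lost shows that $S(\sigma)\preceq S(\sigma+\xi)$ for $\xi\ge0$, as observed in \cite{Forien}. Any configuration with an active particle at every vertex stabilizes to the stationary law \cite{LL}. Therefore
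\begin{equation}\label{eq:dom}
S(\sigma)\preceq S_n\overset{d}=S(\one_V).
\end{equation}

The following comparison uses the embedding idea of \cite{RSZ}.

\begin{lemma}\label{lem:compare}
Let the stacks be standard, and let $A\ge3$.
\begin{enumerate}[label=(\alph*)]
\item Suppose $\|\sigma\|,\|\sigma'\|\le A$ and $\bar\sigma'\ge\bar\sigma+\epsilon$. There are a random $a\in\N^V$ and a second family of standard stacks, with odometers denoted $u'$, such that $u(\sigma,\zeta)\le a+u'(\sigma',\zeta)$ for all $\zeta$. Moreover, $\E\bar a\le C_A\epsilon^{-4}$ and $\P(\bar a>C_A\epsilon^{-4})\le1/n$.
\item If $\|\sigma\|\le A$ and $u=u(\sigma,\infty)$, then $\|u\|\le C_A(1+\bar u)$ with probability at least $1-1/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\theta\in(0,1)$ let $\Delta_x:=\max_{y\sim x}\sup_k(\mathsf N_{xy}(k)-(1+\theta)k/d)$. These variables are i.i.d., and Hoeffding's maximal inequality gives $\P(\Delta_x>t)\le de^{-8\theta t/d}$. Thus $\E\|\Delta\|\le C/\theta$, and $\P(\|\Delta\|>C/\theta)\le1/n$ by Chebyshev's inequality. Any finite $w\in\N^V$ with $w\le\sigma+I(w)$ satisfies $w\le\sigma+(1+\theta)Pw+dP\Delta$. Consequently
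\begin{equation}\label{eq:energy}
\|w\|^2\le(1+\theta)\langle w,Pw\rangle+\|w\|(A+d\|\Delta\|).
\end{equation}
Part (b) follows from this and \eqref{eq:gap} with $\theta=\gamma/2$.

For (a), fire vertices where the current configuration exceeds $\sigma'$ until there are none, and let $a$ count the firings. Lemma~\ref{lem:fire} gives the comparison of odometers. A vertex that fires ends with exactly $\sigma'_x$ particles. By Cauchy--Schwarz, the vertices that end with fewer than $\sigma'_x$ particles have density at least $\delta:=\epsilon^2/A^2$, and $a$ vanishes on them. Taking $\theta=\gamma\delta/2$ in \eqref{eq:energy} gives $\theta\|a\|\le A+d\|\Delta\|$.
\end{proof}

\subsection{Smoothing}
For an integer $r\ge2$ put
$$\tilde P:=\tfrac12(\mathrm{Id}+P),\qquad Q:=\tilde P^{\,r},\qquad H:=\sum_{j<r}\tilde P^{\,j}.$$
Then $\|Qf-\bar f\|\le e^{-\gamma r/2}\|f\|$. In particular,
\begin{equation}\label{eq:rstar}
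\tfrac1{2n}\le Q(x,y)\le\tfrac3{2n}\qquad\text{when }r=r_*:=\lceil2\gamma^{-1}\log(2n)\rceil .
\end{equation}
A string of instructions at a vertex is \emph{balanced} if, for every $k$, each neighbor occurs among any $k$ consecutive jumps a number of times within $k/(dr)+r^3$ of $k/d$. If $q\le1/(2r)$, Hoeffding's inequality gives
\begin{equation}\label{eq:bal}
\P(\text{a string of length $M$ is not balanced})\le2dM^2e^{-4r^2/d}.
\end{equation}

\begin{lemma}\label{lem:smooth}
Suppose that at each vertex outside $B$, the first $M$ instructions are a concatenation of at most two balanced strings. Let $w\in\{0,\dots,M\}^V$, $f\ge0$, and $\eta:=2dr^3+dMP\one_B$.
\begin{enumerate}[label=(\alph*)]
\item If $w\le I(w)+f$, then $w\le3Qw+2H(f+\eta)$.
\item If $w\ge M\wedge(I(w)-f)$, then $w\ge\frac14Qw-H(f+\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|I(w)-Pw|\le Pw/r+\eta$. In case (a) this gives $w\le(1+1/r)\tilde Pw+(f+\eta)/2$. In case (b) it gives $w\ge(1-1/r)\tilde Pw-(f+\eta)/2$. Iterate $r$ times.
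\end{proof}

\subsection{The main estimates}
Let $\ell$ be a large integer, and set
$$L:=\ell^{30},\qquad R:=\ell^5.$$
An \emph{$\ell$-system} consists of a configuration $\sigma$, caps $\zeta\le L$, and independent stacks, with two properties:
\begin{itemize}
\item $\zeta$ vanishes on a set of density at least $\ell^{-4}$;
\item wherever $\zeta_x>0$, the law of the first $L$ instructions at $x$ is within total variation distance $\ell^{-40}$ of the standard law.
\end{itemize}
Write $u$ for its odometer and $m:=\E\bar u$. For $\Omega\subseteq V$ define
$$u^{\Omega,-}:=u(\sigma,\zeta\one_\Omega),\qquad u^{\Omega,+}:=u(\sigma+dLP\one_{\Omega^c},\zeta\one_\Omega)+L\one_{\Omega^c}.$$
Both depend only on the stacks in $\Omega$ and take values in $[0,L]$. Since $u^{\Omega,+}$ is a supersolution, $u^{\Omega,-}\le u\le u^{\Omega,+}$. Let $\tau_\Omega$ be the first time at which a simple random walk is outside $\Omega$.

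\begin{lemma}\label{lem:response}
For large $\ell$, every $\ell$-system has the following properties.
\begin{enumerate}[label=(\alph*)]
\item Adding a configuration $\xi\le\ell^{31}$ to $\sigma$ raises $m$ by at most $2R\bar\xi+\ell^{-4}$.
\item Making all stacks standard changes $m$ by at most $\ell^{-4}$.
\item Setting the caps to zero on $X$ lowers $m$ by at most $3dLR\bar X+\ell^{-4}$.
\item There is $b\ge0$ with $\bar b\le e^{-\gamma\ell/3}$ such that, for all $\Omega$ and $x$,
$$\E\big[u_x^{\Omega,+}-u_x^{\Omega,-}\big]\le dL\big(2\P_x(\tau_\Omega\le R)+b(x)\big).$$
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:local}
Fix $K\ge70$ and let $r:=\lceil2\gamma^{-1}(2K+70)\log\ell\rceil$. Suppose that $\ell$ is large and $n\ge e^{\ell^6}$. Every $\ell$-system has random variables $U_y^\pm$, $y\in V$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $U_y^\pm$ is a function of $\sigma$, $\zeta$, and the stacks in $\Nb(y,2R)$. It is nondecreasing in $\sigma$, and
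$$U_y^-\le Qu^{\Nb(y,2R),-}(y)\le Qu(y)\le U_y^+.$$
\item $\P(|U_y^\pm-\E U_y^\pm|\ge1)\le\exp(-\ell^K)$.
\item $\frac1n\sum_y|\E U_y^\pm-m|\le\ell^{-K}$.
\end{enumerate}
\end{lemma}

We can now state the test described in the introduction. With standard stacks, let
\begin{align*}
m_\ell(\sigma,Z)&:=\E\,\overline{u(\sigma,L\one_{Z^c})},\\
\M_\ell(\mu)&:=\max\big\{m_\ell(\sigma,Z):\bar\sigma\le\mu,\ \|\sigma\|\le1+\mu,\ \bar Z\ge\ell^{-4}\big\}.
\end{align*}
Call $\sigma$ \emph{flat} if $\sigma\le2$. A flat configuration satisfies $\|\sigma\|\le\sqrt{2\bar\sigma}\le1+\bar\sigma$.

\begin{proposition}\label{prop:fast}
Let $\ell$ be large, $n\ge e^{\ell^6}$, and $\mu\in[0,2]$. If $\M_\ell(\mu+4d/\ell)\le\ell/6$, then every flat $\sigma$ with $\bar\sigma\le\mu$ satisfies $\P(\Jumps>\ell n)\le1/n$ in fixed-energy ARW.
\end{proposition}

\begin{proposition}\label{prop:slow}
For each large $\ell$ there is $c>0$ such that the following holds for large $n$. Suppose that $\mu\ge1/\ell$, that $\bar Z\ge\ell^{-4}$, and that $m_\ell(\sigma,Z)\ge\ell/7$ for every flat $\sigma$ with $\bar\sigma\ge\mu$. If $0\le q\le c$ and $\bar\partial\le c$, then every $\sigma\in\N^V$ satisfies
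$$\P\big(\Jumps(\sigma)\le e^{cn}\text{ and at least $\mu n$ particles remain}\big)\le e^{-cn}.$$
\end{proposition}

\section{Proofs of Theorems~\ref{thm:stat} and~\ref{thm:fixed}}\label{sec:main}

\subsection{The threshold}
Fix $\epsilon\in(0,1/4)$ and $A\ge3$. Let $\ell$ be any integer with $\ell\ge C'_A\epsilon^{-4}$, where $C'_A$ is a large constant, and take $n$ large. Define
$$\mu_\ell:=\sup\{\mu\in[0,2]:\M_\ell(\mu)\le\ell/6\}.$$
Proposition~\ref{prop:fast} applies to flat configurations of density at most $\mu_\ell-\epsilon$. Comparing with one of these by Lemma~\ref{lem:compare}(a), we obtain for fixed-energy ARW that
\begin{equation}\label{eq:below}
\P(\Jumps(\sigma)>2\ell n)\le2/n\qquad\text{if }\|\sigma\|\le A\text{ and }\bar\sigma\le\mu_\ell-3\epsilon .
\end{equation}

A configuration with more than $n$ particles never stabilizes without a sink, so Proposition~\ref{prop:fast} also gives $\mu_\ell\le1+2\epsilon$. Hence there are $\sigma'$ and $Z$ with $\bar\sigma'\le\mu_\ell+\epsilon$, $\|\sigma'\|\le3$, $\bar Z\ge\ell^{-4}$, and $m_\ell(\sigma',Z)>\ell/6$. By Lemma~\ref{lem:compare}(a),
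\begin{equation}\label{eq:above}
m_\ell(\sigma,Z)\ge\ell/7\qquad\text{if }\|\sigma\|\le A\text{ and }\bar\sigma\ge\mu_\ell+2\epsilon .
\end{equation}
Thus Proposition~\ref{prop:slow} applies with $\mu=\mu_\ell+2\epsilon$.

Now suppose that the sink is as in Theorem~\ref{thm:stat}(a), or as in (b) with $q_n=e^{-o(n)}$. Firing each particle until it is lost shows that $\E\Jumps(\one_V)=e^{o(n)}$. Proposition~\ref{prop:slow} and Markov's inequality give $S_n<(\mu_\ell+2\epsilon)n$ w.h.p.

For a lower bound we may assume $\mu_\ell>3\epsilon$. Take a flat $\sigma$ with density in $[\mu_\ell-2\epsilon,\mu_\ell-\epsilon]$, and let $u$ be its fixed-energy odometer. By Proposition~\ref{prop:fast} and Lemma~\ref{lem:compare}(b), $\|u\|=O(1)$ w.h.p. Realize the losses by marking each instruction independently with probability $q_n$. The odometer with the sink is then at most $u$. So the number of particles lost is at most the number of marked instructions used by $u$, plus
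$$\sum_{x\in\partial}(\sigma_x+I_x(u))\le\sum_{x\in\partial}(u_x+1)\le n\,\bar\partial^{1/2}(\|u\|+1).$$
Both terms are $o(n)$ in probability. By \eqref{eq:dom}, $S_n\ge(\mu_\ell-3\epsilon)n$ w.h.p.

These two bounds apply in particular to $q_n=1/n$, so
\begin{equation}\label{eq:close}
|\mu(G_n)-\mu_\ell|\le4\epsilon\qquad\text{for large }n.
\end{equation}
As $\epsilon$ is arbitrary, this proves Theorem~\ref{thm:stat}(a) and the ``if'' part of (b). Theorem~\ref{thm:fixed} follows from \eqref{eq:close}, \eqref{eq:below}, and Proposition~\ref{prop:slow}, after dividing $\epsilon$ by $7$ and taking $\ell=\lceil C'_A\epsilon^{-4}\rceil$.

\subsection{Exponentially weak sinks}
We first show, by the weak stabilization argument of \cite{ST}, that
\begin{equation}\label{eq:nontrivial}
p\le\mu(G_n)\le1-\delta,\qquad\text{where }\delta:=(1-p)^{1+1/\gamma}.
\end{equation}
Start from $\one_V$ with $q=1/n$, and fix $x$. Let $\psi(k)$ be the number of particles at $x$ when $x$ has made exactly $k$ jumps and all other vertices are stabilized. It does not depend on the bits $s_x$, it starts from $\psi(0)\ge1$, and it decreases by at most one per step. Let $k_i$ be the first $k$ with $\psi(k)=i$. The vertex $x$ ends empty exactly when $s_x(k+1)=0$ for all $k<k_0$ with $\psi(k)=1$. Hence
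$$\E(1-p)^{k_0-k_1}\le\P(x\text{ ends empty})\le1-p.$$
If we set $s_x\equiv1$, then $k_1$ and $k_0$ are the odometers at $x$ of $\one_V$ and $\one_V+\delta_x$. Firing the extra particle until it is lost gives
$$\E(k_0-k_1)\le\sum_{j\ge0}(1-q)^jP^j(x,x)\le1+1/\gamma .$$
Jensen's inequality now proves \eqref{eq:nontrivial}.

Suppose that $q_n\le e^{-\beta n}$ along a subsequence, with $\beta>0$. Fix a small $\epsilon>0$ and a flat $\sigma$ with $\lfloor(\mu(G_n)-\epsilon)n\rfloor$ particles. By Theorem~\ref{thm:fixed}(b), there is an integer $D$ such that $\Jumps(\sigma)\le Dn$ with probability at least $1/2$ in the fixed-energy model. At least $\delta n$ vertices then end empty. Let $j_x$ be the total number of particles received by $x$. The bits $s_x(j_x+1)$ have not been examined.

Choose a uniform set $X$ of size $k=\lceil3\epsilon n\rceil\le\delta n/2$. With conditional probability at least $(p\delta/2)^k$, every $x\in X$ ends empty and has $s_x(j_x+1)=1$. In that case the odometer of $\sigma$ is a supersolution for $\sigma+\one_X$. So, if $\epsilon$ is small enough, some deterministic $\sigma'$ satisfies
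$$\bar\sigma'\ge\mu(G_n)+\epsilon\qquad\text{and}\qquad\P(\Jumps(\sigma')\le Dn)\ge e^{-\beta n/2}.$$

Start from $\sigma'$. A \emph{cycle} consists of firing one particle until every vertex has fired more than $Dn$ times and the particle is back at its start. Successive cycles are i.i.d.\ and have polynomial mean length. The instructions used in a cycle determine whether the odometer at its beginning sums to at most $Dn$. Lemma~\ref{lem:fire} and Wald's identity give $\E\Jumps(\sigma')\le n^{O(1)}e^{\beta n/2}$. With the sink present, the probability of losing any particle is therefore at most $q_nn^{O(1)}e^{\beta n/2}\to0$. By \eqref{eq:dom}, $S_n\ge(\mu(G_n)+\epsilon)n$ w.h.p.\ along the subsequence. This completes the proof of Theorem~\ref{thm:stat}. \qed

\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

On $\mathbb G$, let $u^{(j)}$ be the odometer with infinite caps on $\Nb(o,j)$ and zero caps elsewhere. By the site-wise construction \cite{Rolla}, fixation is equivalent to $\sup_ju_o^{(j)}<\infty$. Give $G_n$ an i.i.d.\ configuration $\sigma$ with the same marginal law as on $\mathbb G$. For a suitable $A$, we have $\|\sigma\|\le A$ w.h.p., and $\bar\sigma\to\mu$ in probability.

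Suppose that $\mu<\limsup\mu(G_n)$. Along a subsequence, Theorem~\ref{thm:fixed}(b) gives $\Jumps\le Dn$ w.h.p.\ for some constant $D$. Restricting to a ball lowers the odometer, so local convergence yields $\P(u_o^{(j)}>k)\le D/k$ for all $j$ and $k$. Thus ARW on $\mathbb G$ fixates almost surely.

Suppose that $\mu>\liminf\mu(G_n)$. Choose $\epsilon>0$ small and $\ell$ arbitrarily large. By \eqref{eq:close} and \eqref{eq:above}, along a subsequence there are sets $Z$ with $m_\ell(\sigma,Z)\ge\ell/7$ w.h.p. Condition on such a $\sigma$ and apply Lemma~\ref{lem:local} with $K=70$. For a uniform vertex $y$, we have $U_y^-\ge\ell/8$ with probability at least $1-2\ell^{-70}$.

Let $w:=u(\sigma,L\one_{\Nb(y,2R)})$, so that $Qw(y)\ge U_y^-$. Apply Lemma~\ref{lem:smooth}(b) with $M=L$, with $f=1+dL\one_{\Nb(y,2R)^c}$, and with $B$ the set of vertices whose first $L$ instructions are unbalanced. Here $Hf(y)=r$. By \eqref{eq:bal} and Markov's inequality, $dLHP\one_B(y)\le1$ with probability at least $1-\ell^{-2}$. On these events,
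$$w(y)\ge\ell/32-r-2dr^4-1\ge\ell/40 .$$
Passing to the limit gives $\P(u_o^{(2R)}\ge\ell/40)\ge1-1/\ell$. Since $\ell$ is arbitrary, almost surely ARW on $\mathbb G$ does not fixate.

The two conclusions cannot hold for the same $\mu$. Hence $\mu(G_n)$ converges, and its limit is the critical density. \qed

\section{Proof of Theorem~\ref{thm:cutoff}}\label{sec:cutoff}

The lower bound follows from Theorem~\ref{thm:stat}, because the chain contains too few particles.

For the upper bound we use \cite[Theorem 1.2]{HJJM}. It states that for any configuration, possibly containing sleeping particles, and any integer $k\ge1$, the total variation distance from its stabilization to the stationary law is at most
$$k\,\P(\text{some vertex is not visited})+\P(\mathcal H\ge k).$$
Here a vertex is visited if it ever holds an active particle. The variable $\mathcal H$ is the first time by which $n$ independent discrete-time walks, one from each vertex, have all been lost. With $k=\lceil n/q\rceil$, the second term tends to zero.

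By the abelian property we may add all the driving particles at once. Assume $\epsilon<1/2$, and let $\sigma$ consist of the first $\lceil(\mu(G_n)+\epsilon)n\rceil\le2n$ of them. By monotonicity, it is enough to show that the odometer $u$ of $\sigma$ is everywhere positive with probability $1-n^{-\omega(1)}$.

We have $\E\Jumps\le2n/q$. By \eqref{eq:close} and Proposition~\ref{prop:slow}, at least $\epsilon n/2$ particles are lost, except with exponentially small probability. Each jump is a loss independently with probability $q$, so $\epsilon n/(4q)\le\Jumps\le4n/q$, again except with exponentially small probability. Take $r=r_*$ and $M=\lceil4n/q\rceil$. By \eqref{eq:bal}, the first $M$ instructions are balanced at every vertex with probability $1-n^{-\omega(1)}$. Lemma~\ref{lem:smooth}(b) and \eqref{eq:rstar} then give
$$\min_xu_x\ge\frac{\epsilon}{32q}-O(\log^4n)>0.\eqno\qed$$

\section{Proof of Proposition~\ref{prop:fast}}\label{sec:fast}

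Let $\ell$ be large, $n\ge e^{\ell^6}$, and $\nu\in[0,3]$. Suppose that $T:=\M_\ell(\nu+2d/\ell)\le\ell/5$. We will prove the following.
\begin{enumerate}[label=(\roman*)]
\item $\M_{2\ell}(\nu)\le T+1/\ell$.
\item If $n<e^{(2\ell)^6}$, then every flat $\sigma$ with $\bar\sigma\le\nu$ has $\P(\Jumps>(T+4)n)\le1/n$.
\end{enumerate}
To deduce the proposition, put $\ell_j:=2^j\ell$ and $\nu_j:=\mu+4d/\ell_j$, so that $\nu_j=\nu_{j+1}+2d/\ell_j$. By (i) and induction, $\M_{\ell_j}(\nu_j)\le\ell/6+2/\ell$ as long as $n\ge e^{\ell_j^6}$. Apply (ii) at the last such $j$, with $\nu=\nu_{j+1}$.

For the rest of the section, take $K=70$ in Lemma~\ref{lem:local} and set $L':=(2\ell)^{30}$. Fix $\sigma$ with $\bar\sigma\le\nu$ and $\|\sigma\|\le1+\nu$.

\subsection{A dominating system}
Since $\overline{H\sigma}\le3r$, we can choose a set $Z$ of $\lceil\ell^{-4}n\rceil$ vertices on which $H\sigma\le6r$. We will make each vertex of $Z$ a sink and compensate by placing $\ell$ particles on each of its neighbors. The added configuration $\xi:=d\ell P\one_Z$ satisfies $\bar\xi\le\|\xi\|\le2d/\ell$. Therefore $m_\ell(\sigma+\xi,Z)\le T$.

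Let $B$ be the set of vertices whose first $L'$ instructions are unbalanced. By \eqref{eq:bal}, vertices belong to $B$ independently with probability at most $\ell^{-200}$. Hoeffding's inequality gives
\begin{equation}\label{eq:Bsmall}
\P(\bar B>\ell^{-100})\le e^{-\sqrt n}.
\end{equation}
Until \eqref{eq:dominate}, we condition on $B$ and assume that $\bar B\le\ell^{-100}$. The stacks remain independent, and those outside $B$ are within total variation distance $\ell^{-200}$ of standard. Put
$$X_0:=B\cup\{H\sigma>L/10\}\cup\{dL'HP\one_B>1\}.$$
Since $\|H\sigma\|\le4r$, the inequalities of Chebyshev and Markov give $\bar X_0\le\ell^{-59}$.

For each $X\subseteq V$, consider the $\ell$-system with configuration $\sigma+\xi+dL'P\one_X$ and caps $L\one_{(Z\cup B)^c}$. Let $u^X$ be its odometer, let $U^{X,+}$ be as in Lemma~\ref{lem:local}, and define
$$w^X:=u^X+\ell\one_Z+L'\one_X,\qquad\phi^X:=\E U^{X,+}+Q(\ell\one_Z+L'\one_X).$$
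Suppose that $\bar X\le\ell^{-50}$. Parts (a) and (b) of Lemma~\ref{lem:response} give
\begin{equation}\label{eq:wmean}
\E\,\overline{w^X}\le T+3\ell^{-3}.
\end{equation}
By Lemma~\ref{lem:local}(c) and the contraction of $Q$, the average of $|\phi^X-\E\overline{w^X}|$ is at most $\ell^{-69}$. Hence
$$\Psi(X):=X_0\cup\{\phi^X>T+2\}$$
again has density at most $\ell^{-50}$. The map $\Psi$ is increasing in $X$. Iterating it from the empty set therefore reaches a fixed point of density at most $\ell^{-50}$.

From now on $X$ denotes this fixed point, and $w:=w^X$. Call $y$ a \emph{peak} if $y\notin X$ and $Qw(y)>T+3$. By Lemma~\ref{lem:local}(a) and (b), each vertex is a peak with probability at most $\exp(-\ell^{70})$. We claim that
\begin{equation}\label{eq:dominate}
u(\sigma,L'\one_\Lambda)\le w\qquad\text{for every $\Lambda\subseteq V$ containing no peak.}
\end{equation}

Define caps $\zeta$ to be $0$ outside $\Lambda$. Inside $\Lambda$, let them be $L'$ on $X$, $\ell$ on $Z\setminus X$, and $L$ elsewhere. Put $v:=u(\sigma,\zeta)$. On $X\cup Z$ we have $w\ge\zeta$. Also $B\subseteq X$ and $I(w)\le I(u^X)+\xi+dL'P\one_X$. So $w$ is a supersolution for $(\sigma,\zeta)$, and $v\le w$.

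For $y\in\Lambda\setminus X$, Lemma~\ref{lem:smooth}(a) with $M=L'$ and $f=\sigma$ gives
$$v_y\le3(T+3)+2H\sigma(y)+4dr^4+2 .$$
The right side is less than $\ell$ if $y\in Z$, and less than $L$ in any case. Thus none of the caps on $\Lambda\setminus X$ is attained. It follows that $v$ is a supersolution for $(\sigma,L'\one_\Lambda)$, which proves \eqref{eq:dominate}.

\subsection{Doubling the scale}
We prove (i). Let $\bar Z'\ge(2\ell)^{-4}$, and for $z\in V$ put $\Lambda:=\Nb(z,(2\ell)^5)$. A walk from $z$ cannot leave $\Lambda$ within $(2\ell)^5$ steps. Lemma~\ref{lem:response}(d) at scale $2\ell$ therefore gives
$$\E u_z(\sigma,L'\one_{V\setminus Z'})\le\E u_z(\sigma,L'\one_\Lambda)+dL'b(z).$$
By \eqref{eq:Bsmall} and \eqref{eq:dominate}, the expectation on the right is at most
$$\E\big[w_z;\,\bar B\le\ell^{-100}\big]+L'\big(e^{-\sqrt n}+d^{(2\ell)^5+1}\exp(-\ell^{70})\big).$$
Average over $z$ and use \eqref{eq:wmean} to obtain $m_{2\ell}(\sigma,Z')\le T+1/\ell$.

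\subsection{The last scale}
We prove (ii). Now $\ell^{70}\ge2^{-70}(\log n)^{11}$ and $L'>(\log n)^5$. With probability at least $1-1/(2n)$, we have $\bar B\le\ell^{-100}$ and there is no peak in $V$. On this event, $u:=u(\sigma,L')$ satisfies
$$\bar u\le\bar w=\overline{Qw}\le T+3+3L'\bar X\le T+4 .$$
By \eqref{eq:bal}, with probability at least $1-1/(2n)$ the first $L'$ instructions at every vertex are balanced for the parameter $r_*$. Since $\sigma\le2$, Lemma~\ref{lem:smooth}(a) and \eqref{eq:rstar} then give $\max u\le5(T+4)+O(\log^4n)<L'$. No cap is attained, so $u$ is the fixed-energy odometer, and $\Jumps\le(T+4)n$. \qed

\section{Proof of Proposition~\ref{prop:slow}}\label{sec:slow}

Define
$$k_j:=2L(4d)^j,\qquad j_0:=\Big\lceil\frac{43\log\ell}{\log(1+\gamma/2)}\Big\rceil,\qquad N:=8\ell k_{j_0}.$$
Choose $K=K(d,\gamma)\ge70$ so that $N\le\ell^{K-10}$ for all large $\ell$, and take $r$ from Lemma~\ref{lem:local}. Assume that $q,\bar\partial\le\ell^{-80}$, and put $k:=\lfloor nd^{-5R}\rfloor$. If there is no sink and there are more than $n$ particles, then $\Jumps=\infty$, so we exclude this case.

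\subsection{The procedure}
We will fire vertices only where the remaining odometer is positive. By Lemma~\ref{lem:fire}, each such firing lowers that odometer by exactly one at the fired vertex. Hence $\Jumps$ is at least the number of firings, and every particle lost by a firing is lost in the stabilization.

Particles on $\partial$ are discarded. To \emph{flatten} is to fire vertices holding at least three particles until there are none. This terminates almost surely, and the odometer is positive at each vertex that it fires.

Each vertex keeps a \emph{queue}, which holds the revealed but unused beginning of its stack. It has two independent supplies of i.i.d.\ instructions. The first offers it a \emph{block} of $L$ instructions in each round. The second provides single instructions when it must fire with an empty queue, and completes the stack when the procedure ends. Whether an instruction enters the stack never depends on its value, so the resulting stacks have the correct law.

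Flatten the initial configuration. Then perform rounds $t=1,2,\dots,\lceil e^{cn}\rceil$ as follows, writing $\sigma_t$ for the flat configuration at the start of round $t$.

\smallskip\noindent\emph{Step 1.} If $\bar\sigma_t<\mu$, stop. Otherwise, each vertex whose queue has fewer than $L$ instructions appends the block offered in this round. Every queue now has length in $[L,2L)$ and meets at most two blocks.

\smallskip\noindent\emph{Step 2.} A block is \emph{sound} if it is balanced and its conditional probability of being balanced, given the instructions already used from it, is at least $1-\ell^{-2K}$. A vertex is \emph{stale} if its queue contains an instruction offered in round $t-N$ or earlier. Let $W_t$ consist of $\partial$, the stale vertices, and the vertices whose queue meets an unsound block.

For $x\notin W_t$, consider the law of its queue given only the instructions used from its blocks and the fact that these blocks are balanced. On the first $L$ instructions, this law is within total variation distance $2\ell^{-2K}+qL\le\ell^{-40}$ of standard. Let $\nu_t$ be the product of these laws. The configuration $\sigma_t$, the caps $L\one_{(Z\cup W_t)^c}$, and the law $\nu_t$ form an $\ell$-system. With $U_y^-$ as in Lemma~\ref{lem:local}, define
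$$D_t:=\big\{y:\E_{\nu_t}U_y^-<\ell/8+1\big\}\cup\big\{dLH(\one_{W_t}+P\one_{W_t})>1\big\}.$$

\smallskip\noindent\emph{Step 3.} Evaluate the $U_y^-$ on the actual queues. Using a fixed rule, choose a maximal subset $Y_t$ of $\{y\notin D_t:U_y^-<\ell/8\}$ whose points are at distance more than $4R$ from one another. If $\bar W_t>\ell^{-40}$ or $|Y_t|\ge k$, the round \emph{fails} and we stop.

\smallskip\noindent\emph{Step 4.} Let $C_t$ be the set of vertices outside $D_t$ and at distance more than $4R$ from $Y_t$. Fire each vertex of $C_t$ that is occupied in $\sigma_t$ once, and then flatten.

\smallskip
We check that Step 4 is allowed. Let $w$ be the minimum of $L$ and the remaining odometer. For $y\in C_t$ we have $Qw(y)\ge U_y^-\ge\ell/8$. Apply Lemma~\ref{lem:smooth}(b) with $M=L$, $B=W_t$, and $f=1+dL\one_{W_t}$. It gives
$$w_y\ge\ell/32-r-2dr^4-1>0 .$$

A round that does not fail fires many vertices. By the hypothesis of the proposition and Lemma~\ref{lem:response}(b) and (c), the $\ell$-system in Step 2 has $m\ge\ell/7-1$. Lemma~\ref{lem:local}(c) and Markov's inequality then give $\bar D_t\le\ell^{-K}+2dLr\ell^{-40}$. Also, the vertices within distance $4R$ of $Y_t$ have density at most $d^{1-R}$. Thus $\bar C_t\ge1-\ell^{-8}$. At least $\mu n/2$ vertices are occupied, so
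\begin{equation}\label{eq:many}
\text{at least $n/(4\ell)$ distinct vertices fire in the round.}
\end{equation}

If the procedure stops in Step 1, fewer than $\mu n$ particles remain after stabilization. If it completes all its rounds, then $\Jumps>e^{cn}$. So it suffices to find $c'=c'(\ell)>0$ such that each round $t$ is reached and fails with probability at most $e^{-c'n}$. We can then take $c\le c'/3$. Fix $t$, and put $s:=\max(t-N,0)$.

\subsection{Few vertices lie in $W_t$}
By \eqref{eq:bal}, a block is unbalanced with probability at most $\ell^{-4K}$. By Doob's maximal inequality, it has probability at most $\ell^{-2K}$ of being unsound for some length of its used part. A vertex of $W_t\setminus\partial$ that is not stale was offered such a block in one of the last $N$ rounds. These events are independent over vertices. So such vertices have density at most $\ell^{-50}$, except with exponentially small probability.

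There are no stale vertices if $t\le N$, so assume $t>N$. Let $a_x$ count the firings of $x$ in rounds $s,\dots,t-1$, and let $\Gamma_j:=\{a\ge k_j\}$. Stale vertices lie outside $\Gamma_0$. By \eqref{eq:many}, at least $n/(8\ell)$ vertices fire in at least $N/(8\ell)$ of these rounds. Hence $\bar\Gamma_{j_0}\ge1/(8\ell)$.

Call $x$ \emph{skewed} if, for some $j<j_0$ and some neighbor $y$, fewer than $k_j+2$ of its first $k_{j+1}$ instructions from round $s$ onward are jumps to $y$. Given the history through Step 1 of round $s$, all but at most $2L$ of these instructions are fresh. The expected number of fresh jumps to $y$ is at least $3k_j$. By Chernoff's bound, vertices are skewed with conditional probability at most $\ell^{-50}/2$, and they are so independently. Thus the skewed vertices have density at most $\ell^{-50}$, except with exponentially small probability.

Since $\sigma_t\le2$, each $y\notin\partial$ fires at least as often as it receives a particle, minus two. So every neighbor of a vertex of $\Gamma_{j+1}$ that is not skewed lies in $\Gamma_j\cup\partial$. By \eqref{eq:gap}, the outer vertex boundary of a set of density $\theta$ has density at least $\gamma\theta(1-\theta)$. Therefore
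$$\bar\Gamma_j\ge\bar\Gamma_{j+1}+\gamma\bar\Gamma_{j+1}(1-\bar\Gamma_{j+1})-(d+1)\ell^{-50}.$$
While $\bar\Gamma_{j+1}\le1-\ell^{-41}$, the last term is at most half of the gain. The odds $\bar\Gamma/(1-\bar\Gamma)$ then grow by a factor of at least $1+\gamma/2$ at each step. By the choice of $j_0$, we obtain $\bar\Gamma_0\ge1-\ell^{-41}$. Altogether, round $t$ is reached with $\bar W_t>\ell^{-40}$ only with exponentially small probability.

\subsection{Few vertices lie in $Y_t$}
The actual queues do not have conditional law $\nu_t$, because earlier rounds examined them. However, their unused instructions influenced those rounds only through which blocks are balanced and through the sets $Y_i$. We take a union bound over these sets.

Condition on the entire history through Step 1 of round $s$, including the contents of the queues. If $s=0$, there is no such history. Condition also on which of the blocks offered in rounds $s+1,\dots,t$ are balanced. Fix sets $Y_i'$ of size less than $k$, for $\max(s,1)\le i<t$. Using the same supplies of instructions, run these rounds with $Y_i'$ in place of $Y_i$, ignoring all stopping conditions. Then perform Steps 1 and 2 of round $t$.

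Every decision in this modified run depends only on the conditioned information and on instructions already used. Indeed, these determine $\sigma_i$, $W_i$, $\nu_i$, and $D_i$. At a vertex outside $W_t$, the queue consists of blocks offered after round $s$. Consequently, given the conditioned information and all used instructions, the queues outside $W_t$ have law exactly $\nu_t$.

Consider $k$ vertices outside $D_t$ at mutual distances greater than $4R$. Their variables $U_y^-$ depend on disjoint sets of queues. By Lemma~\ref{lem:local}(b), all of them are less than $\ell/8$ with conditional probability at most $\exp(-k\ell^K)$.

If the true procedure reaches round $t$, it agrees with one of the modified runs. There are at most $(en/k)^{kN}$ such runs and at most $(en/k)^k$ choices of the $k$ vertices. Since $\log(en/k)\le6R\log d$ and $N\le\ell^{K-10}$,
$$\P(\text{round $t$ is reached and }|Y_t|\ge k)\le\exp\big(k\,[6(N+1)R\log d-\ell^K]\big)\le e^{-k}.$$
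This is exponentially small in $n$, and the proof is complete. \qed

\section{Proofs of Lemmas~\ref{lem:response} and~\ref{lem:local}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:response}]
Let $V_+:=\{\zeta>0\}$, let $P_+$ be the restriction of $P$ to $V_+$, and put $\kappa:=1+2d\ell^{-10}$. By \eqref{eq:gap} and the Perron--Frobenius theorem, the operator norm of $P_+$ is at most $1-\gamma\ell^{-4}$. Define, with zero extension outside $V_+$,
$$\mathcal G:=\sum_{j\ge0}\kappa^{j+1}P_+^j,\qquad b:=\sum_{j\ge R}\kappa^{j+1}P_+^j\one .$$
For large $\ell$ we have $\kappa^R\le2$ and $\|b\|\le e^{-\gamma\ell/3}$. In particular, $\mathcal G\one\le2R+b$.

Fix $z$. Let $g(x)$ be the supremum of $\E[u_z(\sigma'+\delta_x,\zeta')-u_z(\sigma',\zeta')]$ over all $\ell$-systems with caps $\zeta'\le\zeta$. The supremum is over all configurations $\sigma'$ and all permitted laws of the stacks. Then $0\le g\le L$, and $g$ vanishes outside $V_+$. If $z\notin V_+$, it vanishes everywhere. We claim that
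\begin{equation}\label{eq:sub}
g\le\kappa(\delta_z+Pg)\qquad\text{on }V_+ .
\end{equation}

Take one such system and a vertex $x$ with $\zeta'_x>0$. The conditional expectation of $u_z$ given the stack at $x$ lies between $\E u_z^{V\setminus\{x\},-}$ and $\E u_z^{V\setminus\{x\},+}$. By the definition of $g$, this interval has length at most $dL(\delta_z+Pg)(x)$. Making the stack at $x$ standard therefore changes $\E u_z$ by at most
\begin{equation}\label{eq:swap}
d\ell^{-10}(\delta_z+Pg)(x).
\end{equation}

When the stack at $x$ is standard, firing $x$ sends the extra particle to a uniform neighbor. That neighbor is independent of the remaining stacks, whose law is unchanged. By Lemma~\ref{lem:fire}, the extra particle then raises $\E u_z$ by at most $(\delta_z+Pg)(x)$. Applying \eqref{eq:swap} both with and without the extra particle proves \eqref{eq:sub}.

Iterating \eqref{eq:sub} gives $g(x)\le\kappa(\delta_z+Pg)(x)\le\mathcal G(x,z)$ on $V_+$. Since $\mathcal G$ is symmetric, adding $\xi$ raises $\E u$ by at most $\mathcal G\xi$. Its average is at most $\langle\xi,2R+b\rangle$, which proves (a). For (b), change the stacks one at a time and sum \eqref{eq:swap}. The total change in $m$ is at most $d\ell^{-10}(2R+1)\le\ell^{-4}$. Part (c) follows from $u\le u^{X^c,+}$ and from (a) applied with caps $\zeta\one_{X^c}$.

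Part (d) is trivial if $x\notin\Omega$. Otherwise, apply the bound $\mathcal G\xi$ to the system with caps $\zeta\one_\Omega$ and to $\xi=dLP\one_{\Omega^c}$. For a simple random walk $(X_j)$, this gives
$$\E\big[u_x^{\Omega,+}-u_x^{\Omega,-}\big]\le dL\sum_{j\ge0}\kappa^{j+1}\P_x\big(X_0,\dots,X_j\in\Omega\cap V_+,\ X_{j+1}\notin\Omega\big).$$
The terms with $j<R$ sum to at most $2\P_x(\tau_\Omega\le R)$, and the others to at most $b(x)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Put $h:=\sum_{j=0}^RP^j$ and $\alpha:=\ell^{-K-60}$. Define
$$\Omega_{y,x}:=\big\{z:h(x,z)>\alpha^{-1}(Qh)(y,z)\big\},\qquad U_y^\pm:=\sum_xQ(y,x)\,u_x^{\Omega_{y,x},\pm}.$$
If $Q(y,x)>0$, then $\Omega_{y,x}\subseteq\Nb(x,R)\subseteq\Nb(y,2R)$. This gives (a).

By Markov's inequality, the domains overlap little:
\begin{equation}\label{eq:overlap}
\sum_xQ(y,x)\one\{z\in\Omega_{y,x}\}\le\alpha\qquad\text{for all }y,z.
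\end{equation}
We now use Finner's inequality \cite{Finner}, as in the tail bound for read-$k$ families \cite{GLSS}. Suppose that $f_i\ge0$ depends on the coordinates in $\Omega_i$ of a product space, and that weights $t_i\ge0$ satisfy $\sum_{i:z\in\Omega_i}t_i\le1$ for every $z$. The inequality states that $\E\prod_if_i^{t_i}\le\prod_i(\E f_i)^{t_i}$.

By \eqref{eq:overlap} we may take $t_x=Q(y,x)/\alpha$. Take $f_x$ to be the exponential of $\theta\alpha$ times the centered variable $u_x^{\Omega_{y,x},\pm}$. Hoeffding's lemma then gives, for every real $\theta$,
$$\E\exp\big(\theta(U_y^\pm-\E U_y^\pm)\big)\le\exp(\theta^2\alpha L^2/8).$$
So the probability in (b) is at most $2\exp(-2/(\alpha L^2))=2\exp(-2\ell^K)$.

For (c), we show that the walk from $x$ typically stays in $\Omega_{y,x}$. A union bound gives
$$\P_x(\tau_{\Omega_{y,x}}\le R)\le\sum_{z\notin\Omega_{y,x}}h(x,z)\le\alpha^{-1/2}\sum_z\sqrt{h(x,z)}\,\sqrt{(Qh)(y,z)}.$$
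Let $g_z:=\sqrt{h(\cdot,z)}$ and $f_z:=\sqrt{(Qh)(\cdot,z)}$. Both have squared norm $(R+1)/n$. The support of $g_z$ has density at most $d^{R+1}/n\le e^{-\ell^6/2}$. Hence
$$\|Qg_z\|\le\bar g_z+e^{-\gamma r/2}\|g_z\|\le2\ell^{-2K-70}\|g_z\|.$$
It follows that
$$\frac1n\sum_{y,x}Q(y,x)\P_x(\tau_{\Omega_{y,x}}\le R)\le\alpha^{-1/2}\sum_z\langle f_z,Qg_z\rangle\le4\ell^{-3K/2-35}.$$
By Lemma~\ref{lem:response}(d), the average over $y$ of $\E[U_y^+-U_y^-]$ is at most $\ell^{-K}/2$. Finally, $\E U_y^-\le Q(\E u)(y)\le\E U_y^+$ and $\|Q(\E u)-m\|\le Le^{-\gamma r/2}\le\ell^{-K}/2$. This proves (c).
\end{proof}

\appendix
\section{Notation}\label{sec:notation}
\begin{itemize}
\item $\N=\{0,1,2,\dots\}$, and $\delta_x$ is the indicator of the vertex $x$. Inequalities between functions on $V$ are pointwise.
\item Constants depend on $d$, $\gamma$, and any displayed parameters. The phrase ``$\ell$ is large'' means that $\ell$ exceeds a constant depending only on $d$, $\gamma$, and $K$.
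\item An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$ as $n\to\infty$. A probability is \emph{exponentially small} if it is at most $e^{-cn}$ for large $n$, with $c>0$ independent of $n$.
\item $X\preceq Y$ denotes stochastic domination, $\overset d=$ equality in law, and $\overset\P\to$ convergence in probability.
\end{itemize}

\end{document}
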